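\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\def\RR{{\mathbb R}}\def\CC{{\mathbb C}}
\def\A{{\cal A}}\def\B{{\cal B}}\def\D{{\cal D}}\def\E{{\cal E}}\def\F{{\cal F}}
\def\H{{\cal H}}\def\K{{\cal K}}\def\M{{\cal M}}\def\N{{\cal N}}\def\W{{\cal W}}
\def\bj{{\bf j}}\def\ba{{\bf a}}\def\sM{{\sf M}}
\def\<{\langle}\def\>{\rangle}
\def\re{\operatorname{Re}}\def\im{\operatorname{Im}}
\def\supp{\operatorname{supp}}\def\Ad{\operatorname{Ad}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Two-dimensional QCD from ground state representations of loop algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a compact simple Lie group. We regard the real line as a light ray
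and couple a Yang--Mills field to the loop algebra on it, either in the ground
state representation of any level or in the Fock space of quarks of any mass.
We prove that the light-front Hamiltonian generates a causal dynamics on the
colour singlets. For every value of the coupling, this gives a Poincar\'e
covariant Haag--Kastler net on two-dimensional Minkowski space with the
Reeh--Schlieder property. We determine exactly when it has a mass gap, and for
massive quarks we prove the existence of an isolated mass shell.
\end{abstract}

\section{Introduction}
The vacuum representations of loop groups are the basic examples of chiral
conformal field theory \cite{PS,GF,Wa}. Tanimoto \cite{T11} showed that they
stay rigid when the circle is replaced by the line: at each level, the loop
algebra of the line has exactly one ground state representation. Janssens and
Neeb \cite{JN} carried this over to compactly supported gauge groups. Ground
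states of other conformal nets are studied in \cite{T18}.

This rigidity also has a meaning for massive theories. Let the line be a light
ray in two-dimensional Minkowski space. Translations along it have a positive
generator $P$, so the vacuum of any theory with currents on the ray restricts to
a ground state of the loop algebra. By \cite{T11}, this restriction carries no
information on the interaction. All the dynamics must lie in the generator $P^-$
of the other lightlike translation. One is thus led to ask whether the ground
state representation of a non-abelian loop algebra admits a $P^-$ which makes it
a massive local quantum field theory.

Physics has had a candidate since 't Hooft's work on two-dimensional quantum
chromodynamics \cite{tH}. In the light-cone gauge, Gauss' law expresses the
electric field by the colour current $J$, and formally
\begin{equation}\label{formal}
P^-=\frac{g^2}{2}\sum_a\int {:}(\partial^{-1}J^a)^2{:}\,dx+(\text{quark mass term}).
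\end{equation}
This operator is nonlocal along the ray, and it is not evident that its dynamics
respects Einstein causality.

We prove that it does. For every compact simple gauge group, every quark
representation, every mass $m\ge0$ and every coupling $g>0$, and also for the
loop algebra alone at every level $k$, we obtain the following.
\begin{itemize}
\item The Hamiltonian (\ref{formal}) defines a Poincar\'e covariant
Haag--Kastler net on the whole of Minkowski space. The vacuum is unique, and it
is cyclic for every double cone (Corollary \ref{net}).
\item Only colour singlets have finite energy (Lemma \ref{singlet}).
\item For $m>0$ there is a mass gap. For $m=0$ the nonzero mass spectrum lies
above $g\sqrt{(k+h^\vee)/2\pi}$, and massless states are absent exactly when the
coset by the colour currents is trivial (Theorem \ref{gap}). This covers the loop
algebra alone and one massless adjoint Majorana quark.
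\item For $m>0$ the lowest mass is an isolated eigenvalue, so the theory has a
stable particle (Theorem \ref{particle}).
\end{itemize}

To our knowledge, no non-abelian gauge theory with dynamical matter was
previously known to satisfy these axioms. Pure Yang--Mills theory in two
dimensions is well understood \cite{Dr}, but has no propagating degrees of
freedom. Abelian models with matter were constructed in \cite{FS,BFS}. For
non-abelian models with matter there are results on the Euclidean measure
\cite{KK} and on stochastic quantization in finite volume \cite{CCHS}. In the
physics literature, the reduction of massless QCD to the current algebra is due
to Kutasov and Schwimmer \cite{KS}, and the criterion for a gap was derived from
(\ref{formal}) by Delmastro, Gomis and Yu \cite{DGY}. Our proof of the gap is a
short quantitative version of their reasoning. The main work is the proof of
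causality.

Causality amounts to showing that $e^{-itP^-}$, $t\ge0$, maps the algebra of a
half-line into itself, that is, implements a Longo--Witten endomorphism
\cite{LW}. The passage from there to a net is due to Borchers \cite{Bo}.
Bischoff and Tanimoto \cite{BT} described the light-ray form of this scheme, and
operator-algebraic constructions of this kind have produced integrable models
\cite{Le,T14}. The Longo--Witten endomorphisms of loop group nets in \cite{Bi}
come from second quantization, which is not available for (\ref{formal}).

Our method is to give up unitarity at an intermediate stage. We let auxiliary
oscillators interact with the current at one point after another, so that
influence travels in one direction only. This device is borrowed from cascaded
systems in quantum optics \cite{Ga,Ca}. It yields a damped version of
(\ref{formal}) which is causal in a sense expressed by two operator inequalities.
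The inequalities survive the removal of all cutoffs. On the singlets the limit is
unitary, and they become the required inclusion of algebras.

We take (\ref{formal}) as the definition of the model. We do not compare it with
a Euclidean lattice limit. We show that the net contains no free massive scalar
field, but we do not prove that its scattering matrix is nontrivial.

Section 2 collects facts on currents on the line. Section 3 defines the
Hamiltonian and bounds its spectrum. Section 4 proves causality and constructs
the net. Section 5 proves the existence of particles. Section 6 compares the net
with free fields and lists what remains open.

\section{Preliminary}
Let $G$ be compact, simple and simply connected, with dual Coxeter number
$h^\vee$. We choose hermitian generators with $[t^a,t^b]=i\sum_c f^{abc}t^c$ and
$\sum_{c,d}f^{acd}f^{bcd}=h^\vee\delta^{ab}$. We write $e_\omega(x)=e^{i\omega x}$
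and $\hat f(\omega)=\int e^{-i\omega x}f(x)dx$. Inner products are linear in the
second variable.

\subsection{The nets on the light ray}
We treat two cases together. In each there are a Hilbert space $\H$, a vacuum
$\Omega$, von Neumann algebras $\F(I)$ for intervals $I\subset\RR$, and currents
of level $k$:
\[
[J^a(f_1),J^b(f_2)]=i\sum_cf^{abc}J^c(f_1f_2)+\frac{ik}{4\pi}\delta^{ab}\int f_1f_2'.
\]
\begin{itemize}
\item[(A)] \emph{The loop algebra alone.} $\H$ is the ground state
representation of level $k\ge1$ and $\F$ is the loop group net. We put $m=0$.
\item[(B)] \emph{Quarks.} $R\ne0$ is a finite-dimensional real orthogonal
representation of $G$ without invariant vectors. $\H$ is the fermionic Fock space
over $L^2(\RR_+)\otimes R_\CC$, with number operator $N$. The net $\F$ is
generated by
\[
\psi(x)=(2\pi)^{-1/2}\int_0^\infty\bigl(b(p)e^{-ipx}+b(p)^*e^{ipx}\bigr)dp .
\]
Here $J^a=\frac12{:}\psi t^a\psi{:}$ and $\operatorname{tr}_R(t^at^b)=k\delta^{ab}$.
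We fix $m\ge0$. Dirac quarks are included by regarding a complex representation
as a real one.
\end{itemize}

Let $P\ge0$ generate the translations, $\Ad e^{iyP}(J^a(f))=J^a(f(\cdot-y))$, and
let $\H_\Lambda$ be its spectral subspace for $[0,\Lambda]$. Let $L_0$ be the
conformal Hamiltonian. We use the following standard facts
\cite{PS,GF,Wa,CKL,GKO}.
\begin{itemize}
\item[(F1)] $\F$ is a graded-local M\"obius covariant net, with trivial grading
in case (A), and $\ker P=\CC\Omega$. The group $G$ acts by internal symmetries,
with generators $Q^a$. The fixed point net $\F^G$, on the space $\H^G$ of
singlets, has the Reeh--Schlieder and Bisognano--Wichmann properties and
satisfies twisted Haag duality on the circle.
\item[(F2)] For Schwartz $f$, $J^a(f)$ preserves the smooth vectors of $L_0$ and
obeys linear energy bounds. For real $f$ it is essentially self-adjoint there.
The unitary $e^{iJ^a(f)}$ is even, normalizes every $\F(I)$, and belongs to
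$\F(I)$ if $\supp f\subset I$.
\item[(F3)] Let $T_S=\frac{2\pi}{k+h^\vee}\sum_a{:}J^aJ^a{:}$ be the Sugawara
tensor and $P_S=\int T_S$. The operators $P_S$ and $P-P_S$ are positive and
commute. The coset tensor $T-T_S$ commutes with the currents. It vanishes in case
(A), and in case (B) it vanishes exactly when
\begin{equation}\label{conformal}
\tfrac12\dim R=\frac{k\dim G}{k+h^\vee}.
\end{equation}
\end{itemize}

\subsection{Annihilation operators}
Apply products of the generating fields, $J$ in case (A) and $\psi$ in case (B),
to $\Omega$. Smear them with functions of several variables whose Fourier
transforms are in $C_c^\infty$. Let $\D$ be the span of the resulting vectors. They
are smooth for $L_0$ and have bounded momentum. The space $\D$ is dense and
translation invariant, hence a core for $P$. It is preserved by the projection
$e_G$ onto $\H^G$, and by $J^a(f)$ for $\hat f\in C_c^\infty$.

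For $\omega\ge0$ and $\xi\in\D$, define $j^a(\omega)\xi\in\D$ by commuting the
formal operator $J^a(e_\omega)$ through the fields and letting it annihilate
$\Omega$. The result is smooth in $\omega\in[0,\infty)$, and $j^a(0)=Q^a$. If
$\hat f\in C_c^\infty(0,\infty)$, then $J^a(f)\Omega=0$ by positivity of $P$, as in
\cite[Lemma 5.2]{T11}. Therefore
\begin{equation}\label{ann}
J^a(f)\xi=\frac1{2\pi}\int_0^\infty\hat f(\omega)j^a(\omega)\xi\,d\omega .
\end{equation}
This shows that $j^a(\omega)$ is well defined. It lowers momentum by $\omega$, so
$j^a(p)\xi$ and $j^a(p)j^a(q)\xi$ are bounded, compactly supported functions of
$p,q\ge0$.

For general $f$, call the right side of (\ref{ann}) $J^a_-(f)\xi$. Matrix elements
of $J^a(x)$ between smooth vectors are integrable in $x$, so the single frequency
$0$ does not contribute to them. Hence $J^a(f)=J^a_-(f)+J_-^a(\bar f)^*$ on $\D$.
For each fixed $a$ we have canonical commutation relations,
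\begin{equation}\label{ccr}
[j^a(p),j^a(q)]=0,\qquad [j^a(p),j^a(q)^*]=\tfrac k2\,p\,\delta(p-q).
\end{equation}

\begin{lemma}\label{sugawara}
For $\xi\in\D$ we have
$\sum_a\int_0^\infty\|j^a(\omega)\xi\|^2d\omega=\frac{k+h^\vee}2\<\xi,P_S\xi\>$.
\end{lemma}
\begin{proof}
For fixed $a$ the commutator of $J^a$ with itself is a scalar. Normal ordering of
$J^a(x)J^a(y)$, on the circle or on the line, therefore just subtracts the vacuum
expectation. Thus
\[
\frac{k+h^\vee}{2\pi}\<\xi,T_S(x)\xi\>
=2\sum_a\|J^a_-(x)\xi\|^2+2\re\sum_a\<\xi,J^a_-(x)^2\xi\>.
\]
Integrate over $x$. The last term contributes nothing, because its Fourier
transform is continuous and vanishes at $0$. Plancherel's theorem gives the claim.
\end{proof}

So $(\bj\xi)(\omega)=(j^a(\omega)\xi)_a$ extends by continuity to the form domain of
$P$, with values in $L^2(\RR_+;\H^{\dim G})$. It intertwines $P$ with $P+\omega$, and by
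(F3) also $P_S$ with $P_S+\omega$. In particular,
\begin{equation}\label{jbound}
\|\bj\xi\|^2\le C\<\xi,P\xi\>,\qquad \|\bj^*\zeta\|^2\le C\<\zeta,(P+\omega)\zeta\>.
\end{equation}

\section{The light-front Hamiltonian}
Put
\[
(\ba\xi)(\omega)=\frac g{\sqrt{2\pi}}(\bj\xi)(\omega)\ \oplus\ m\sqrt{\omega/2}\;b(\omega)\xi ,
\]
omitting the second summand in case (A). This map is bounded on each $\H_\Lambda$.
For a bounded function $\phi$ on $\RR_+$, the operator
\begin{equation}\label{Hphi}
H(\phi)=\ba^*\phi\,\ba=\frac{g^2}{2\pi}\bj^*\phi\,\bj+\frac{m^2}2d\Gamma(p\phi(p))
\end{equation}
commutes with $P$ and $G$, and has norm at most $C\Lambda\|\phi\|_\infty$ on
$\H_\Lambda$. The expression (\ref{formal}) corresponds to $\phi(\omega)=\omega^{-2}$.
On $\H_\Lambda$ we therefore consider the form
\[
q(\xi)=\int_0^\infty\omega^{-2}\|(\ba\xi)(\omega)\|^2d\omega
\]
on the set where it is finite. It is closed, being an increasing limit of bounded
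positive forms.

\begin{lemma}\label{singlet}
The domain of $q$ is a dense subspace of $\H^G_\Lambda=\H^G\cap\H_\Lambda$.
\end{lemma}
\begin{proof}
For $\xi\in e_G\D$ we have $j^a(0)\xi=0$, so $j^a(\omega)\xi=O(\omega)$. In case (B)
the mass term is finite if the wave functions are supported away from zero
momenta. Spectral projections of $P$ do not increase $q$. This proves density.

Conversely, let $q(\xi)<\infty$. Take $\hat f\in C_c^\infty(0,\infty)$ with $f(0)=1$,
and put $f_r(x)=f(x/r)$. For $\eta\in\D$, (\ref{ann}) gives $J^a(f_r)\eta\to Q^a\eta$ as
$r\to\infty$. The scalar $[J^a(f_r),J^a(\bar f_r)]$ does not depend on $r$. So
$J^a(\bar f_r)\eta$ is bounded, and by taking adjoints it converges weakly to
$Q^a\eta$. By (\ref{ann}) and the Schwarz inequality,
\[
|\<J^a(\bar f_r)\eta,\xi\>|\le C\|\eta\|\,q(\xi)^{1/2}\|\omega\hat f_r\|_2=O(r^{-1/2}).
\]
Hence $\xi$ is orthogonal to every $Q^a\eta$, and it is a singlet.
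\end{proof}

\begin{definition}
The light-front Hamiltonian $P^-$ is the positive self-adjoint operator on $\H^G$
whose restriction to each $\H^G_\Lambda$ is associated with $q$. The mass operator
is $M=(2PP^-)^{1/2}$.
\end{definition}

The form $q$ is translation invariant, so the restrictions are compatible and $P^-$
commutes strongly with $P$. A dilation which multiplies $P$ by $\lambda$ multiplies
$q$ by $\lambda^{-1}$. Thus
\[
U(x)=e^{i(x^+P^-+x^-P)},\qquad x=(x^+,x^-)\in\RR^2,
\]
together with the dilations as boosts, is a positive energy representation of the
connected Poincar\'e group. Up to a scalar, $\Omega$ is its only translation
invariant vector. The original line is the light ray $x^+=0$.

\begin{theorem}\label{gap}
Let $\Pi$ be the support projection of $P_S$ and $m_*^2=g^2(k+h^\vee)/2\pi$. Then
\[
M^2\ge m_*^2\,\Pi+m^2N^2 ,
\]
where the last term is absent in case (A). In particular there is a mass gap if
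$m>0$. If $m=0$, then $\ker M=\ker P_S$ and $M\ge m_*$ on its orthogonal complement
in $\H^G$. For $m=0$ there is a mass gap in case (A), and in case (B) exactly when
(\ref{conformal}) holds.
\end{theorem}
\begin{proof}
Let $P^-_0$ be the Hamiltonian for $m=0$. Since $\bj$ intertwines $P_S$ with
$P_S+\omega$, the operator $P_0^-$ commutes with $P_S$. If $\xi$ has $P_S$-spectrum in
$(\Lambda',\Lambda]$, then $(\bj\xi)(\omega)=0$ for $\omega>\Lambda$, because $P_S\ge0$.
Lemma \ref{sugawara} gives
\[
\<\xi,P^-_0\xi\>\ge\tfrac12m_*^2\,\Lambda'\Lambda^{-2}\|\xi\|^2 .
\]
Refining the spectral intervals, we get
$2P_0^-\ge m_*^2P_S^{-1}\Pi\ge m_*^2P^{-1}\Pi$. For the mass term use
$(\sum p_i)(\sum p_i^{-1})\ge N^2$. All these forms commute with $P$, so the
inequality follows.

By Lemma \ref{sugawara}, $P_0^-$ vanishes on $\ker P_S$. If $T=T_S$, this kernel is
$\CC\Omega$. Otherwise it contains nonzero vectors $(T-T_S)(f)\Omega$ orthogonal to
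$\Omega$. Now apply (F3).
\end{proof}

\section{Causality of the light-front dynamics}
Let $\M=\F(\RR_+)$, acting on the whole space $\H$.

\begin{definition}
A contraction $K$ on $\H$ is \emph{causal} if for every $A\in\M$ with $0\le A\le1$
there is $\tilde A\in\M$ such that
\begin{equation}\label{causal}
K^*AK\le\tilde A,\qquad K^*(1-A)K\le1-\tilde A .
\end{equation}
\end{definition}

\begin{lemma}\label{semigroup}
\begin{enumerate}
\item Products and strong limits of causal contractions are causal.
\item The projection $e_G$ is causal.
\item Let $V:\H\to\H\otimes\E$ be an isometry with $V^*(\M\otimes1)V\subset\M$, and let
$v\in\E$ be a unit vector. Then $(1\otimes\<v|)V$ is causal.
\end{enumerate}
\end{lemma}
\begin{proof}
The inequalities (\ref{causal}) imply $0\le\tilde A\le1$, so they can be iterated.
For a strong limit, take a weak limit point of the operators $\tilde A$. For $e_G$,
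let $\tilde A$ be the average of $A$ over $G$; then $e_GAe_G=\tilde Ae_G\le\tilde A$. For
the third statement take $\tilde A=V^*(A\otimes1)V$ and use
$A\otimes|v\>\<v|\le A\otimes1$. The same arguments apply to $1-A$.
\end{proof}

We approximate $\omega^{-2}$ by
\[
\phi_{\alpha,\epsilon}(\omega)=\frac1{(\omega-i\alpha)(\omega-i\epsilon)}.
\]
For the next three lemmas, fix $\alpha,\epsilon>0$ and write $\phi=\phi_{\alpha,\epsilon}$.
On $\RR_+$ the function $\im\phi$ is nonnegative, bounded and $O(\omega^{-3})$. So
\[
c(y)=\frac1\pi\int_0^\infty\im\phi(\omega)\,e^{i\omega y}d\omega
\]
is positive definite and of class $C^1$, with bounded derivative. The function
$\phi$ is holomorphic in the lower half-plane, so $\int_\RR\phi(\omega)e^{-i\omega y}d\omega=0$
for $y\ge0$. Since $\phi(-\omega)=\overline{\phi(\omega)}$, this gives
\begin{equation}\label{kernel}
c(|y|)=\frac{-i}{2\pi}\int_\RR\phi(|\omega|)e^{i\omega y}d\omega .
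\end{equation}
Thus the damped Coulomb kernel is a covariance whose arguments have been put in
increasing order.

Fix a real Schwartz function $\chi$ with $\chi(0)=1$ and $\supp\hat\chi\subset[-1,1]$.
Put $\chi_r(x)=\chi(x/r)$ and
\[
\kappa_r(x,y)=\chi_r(x)\,c(|x-y|)\,\chi_r(y).
\]
For a symmetric kernel $\kappa$ which is a finite sum of products of Schwartz
functions, let
\[
B(\kappa)=\frac12\sum_a\iint\kappa(x,y)\,{:}J^a(x)J^a(y){:}\,dx\,dy .
\]

\begin{lemma}\label{wick}
For $\xi\in\D$ we have $\|B(\kappa)\xi\|\le C_\xi\|\kappa\|_{H^1(\RR^2)}$. The continuous
extension to symmetric kernels in $H^1$ satisfies
\[
\lim_{r\to\infty}B(\kappa_r)\xi=\frac{-i}{2\pi}\,\bj^*\phi\,\bj\,\xi .
\]
\end{lemma}
\begin{proof}
All momentum integrals in this proof are over $\RR_+$. Splitting the currents
into their two parts gives
\[
8\pi^2B(\kappa)=\sum_a\bigl(X_a(\kappa)+X_a(\bar\kappa)^*\bigr)+2\,\bj^*\kappa_+\bj ,
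\]
where
\[
X_a(\kappa)=\iint\hat\kappa(p,q)j^a(p)j^a(q)\,dp\,dq,\qquad
(\kappa_+\zeta)(p)=\int\hat\kappa(-p,q)\zeta(q)\,dq .
\]
By (\ref{ccr}),
\begin{multline}\label{pair}
\|X_a(\kappa)^*\xi\|^2=\|X_a(\kappa)\xi\|^2
+2k\int p\,\Bigl\|\int\hat\kappa(p,q)j^a(q)\xi\,dq\Bigr\|^2dp\\
+\frac{k^2}2\|\xi\|^2\iint pq\,|\hat\kappa(p,q)|^2dp\,dq .
\end{multline}
These identities are algebraic when the factors of $\kappa$ have compactly
supported Fourier transforms, and they extend by continuity. The functions
$j^a(q)\xi$ and $j^a(p)j^a(q)\xi$ are bounded and compactly supported. So each term in
(\ref{pair}) is at most $C_\xi\|\kappa\|_{H^1}^2$. By (\ref{jbound}),
\[
\|\bj^*\kappa_+\bj\xi\|^2\le C_\xi\iint(1+p)|\hat\kappa(-p,q)|^2dp\,dq .
\]
This proves the bound.

By (\ref{kernel}), the Fourier transforms of $\kappa_r$ and $\bar\kappa_r$ are bounded by
$Cr$ and vanish for $|p+q|>2/r$. For these kernels each term of (\ref{pair}) is
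$O(r^{-2})$. Multiplication by $\chi_r$ tends strongly to $1$ on $L^2(\RR)$, so
$(\kappa_r)_+$ tends strongly to multiplication by $-2\pi i\phi$. For $r\ge1$ the
vectors $(\kappa_r)_+\bj\xi$ stay in a bounded spectral subspace of $P+\omega$, on which
$\bj^*$ is bounded. The limit follows.
\end{proof}

The next lemma is the central step.

\begin{lemma}\label{cascade}
For $t\ge0$, the contraction $\exp(it\,\bj^*\phi\,\bj/2\pi)$ is causal.
\end{lemma}
\begin{proof}
Fix $r$ and a mesh $\delta>0$. For $|n|\le\delta^{-2}$ put $x_n=n\delta$ and choose a real
function $u_n\in C_c^\infty(x_{n-1},x_{n+1})$. The matrix
\[
c_{nl}=\chi_r(x_n)\,c(x_l-x_n)\,\chi_r(x_l)
\]
is positive semidefinite. Writing it as a Gram matrix, we obtain self-adjoint
field operators $\varphi_n^a$ on a bosonic Fock space $\E$, with vacuum $v$, such that
$\<v,\varphi_n^a\varphi_l^bv\>=\delta^{ab}c_{nl}$. For fixed $n$ they commute. For $s>0$ put
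\[
W_n=\prod_a\exp\bigl(i\sqrt s\,J^a(u_n)\otimes\varphi_n^a\bigr),\qquad
W=\cdots W_{-1}W_0W_1\cdots ,
\]
with any fixed order of the index $a$.

Consider $W^*(A\otimes1)W$ for $A\in\M$. The factors with $n<0$ act first, and they
commute with $A\otimes1$ by locality. The factor $W_0$ is decomposable over the joint
spectrum of the $\varphi_0^a$, and its fibres normalize $\M$ by (F2). So it takes
$A\otimes1$ into $\M\,\bar\otimes\,B(\E)$. The factors with $n>0$ belong to this algebra.
By Lemma \ref{semigroup}, applied to $V\xi=W(\xi\otimes v)$, the contraction
\[
K(s)=(1\otimes\<v|)\,W\,(1\otimes|v\>)
\]
is causal.

Expand the factors of $W$ by Taylor's formula, starting from the right. The energy
bounds give, for $\xi\in\D$ and $s\le1$,
\begin{equation}\label{taylor}
\|(K(s)-1+sL)\xi\|\le Cs^{3/2}\|(1+L_0)^3\xi\| ,
\end{equation}
where $C$ depends on $r$, $\delta$ and the $u_n$, and
\[
L=\sum_a\Bigl(\frac12\sum_nc_{nn}J^a(u_n)^2+\sum_{n<l}c_{nl}J^a(u_n)J^a(u_l)\Bigr).
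\]
For $n\le l$ we have $c_{nl}=\kappa_r(x_n,x_l)$. Hence $L=B(\kappa_{r,\delta})+z$, where
\[
\kappa_{r,\delta}=\sum_{n,l}\kappa_r(x_n,x_l)\,u_n\otimes u_l,\qquad z=\<\Omega,L\Omega\>.
\]
We remove $\im z$ by multiplying $K(s)$ by a phase, which does not affect
causality. The real part is
\begin{equation}\label{loss}
\re z=\frac1{2\pi}\sum_a\int_0^\infty\im\phi(\omega)\,\|J^a(f_\omega)\Omega\|^2d\omega,
\qquad f_\omega=\sum_n\chi_r(x_n)e^{i\omega x_n}u_n .
\end{equation}

We now choose the $u_n$. Suppose for a moment that they are the piecewise linear
hat functions of the grid. The kernel $\kappa_r$ is Lipschitz and is $C^1$ off the
diagonal, and both it and its gradient decay rapidly. By dominated convergence,
$\kappa_{r,\delta}\to\kappa_r$ in $H^1(\RR^2)$ as $\delta\to0$. Likewise $f_\omega\to\chi_re_\omega$ in
$H^1(\RR)$, with $\|f_\omega\|_2\le C_r$ and $\|f'_\omega\|_2\le C_r(1+\omega)$. For each $\delta$
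there are finitely many hat functions, and their coefficients are bounded. So we
can take smooth $u_n$ so close to them in $H^1$ that these statements remain true.

We have
\[
\|J^a(f)\Omega\|^2=\frac k{8\pi^2}\int_0^\infty p\,|\hat f(-p)|^2dp\le C\|f\|_2\|f'\|_2 ,
\]
and $(1+\omega)\im\phi$ is integrable. So, as $\delta\to0$, (\ref{loss}) tends to a
constant multiple of
\[
\int_0^\infty\im\phi(\omega)\int_0^\infty p\,|\hat\chi(-p-r\omega)|^2dp\,d\omega .
\]
The inner integral is bounded and vanishes for $\omega>1/r$. The expression
therefore tends to $0$ as $r\to\infty$.

Choose successively $r_\nu\to\infty$, then $\delta_\nu$ small, then $s_\nu$ small. By
(\ref{taylor}) and Lemma \ref{wick}, we obtain causal contractions $K_\nu$ and
numbers $s_\nu\to0$ with
\[
s_\nu^{-1}(K_\nu-1)\xi\longrightarrow\frac i{2\pi}\bj^*\phi\,\bj\,\xi\qquad(\xi\in\D).
\]
Since $\im\phi\ge0$, the operator on the right generates a contraction semigroup on
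each $\H_\Lambda$, hence on $\H$. It is bounded relative to $P$, so $\D$ is a core for
the generator. By Chernoff's product formula in the form
\cite[Chapter 1, Theorem 6.5]{EK}, this convergence on a core implies that
$K_\nu^{\lfloor t/s_\nu\rfloor}$ converges strongly to the semigroup. Lemma
\ref{semigroup} completes the proof.
\end{proof}

\begin{lemma}\label{mass}
For $t\ge0$, the contraction $e^{itH(\phi)}$ is causal.
\end{lemma}
\begin{proof}
Both terms in (\ref{Hphi}) are bounded on $\H_\Lambda$. By the Lie product formula and
Lemma \ref{cascade}, it suffices to treat $\Gamma(\beta)$ in case (B), where
$\beta(p)=e^{itp\phi(p)}$. We have $|\beta|\le1$ on $\RR_+$. Consider the isometry
\[
V=\Gamma\bigl(\beta\oplus(1-|\beta|^2)^{1/2}\bigr):\H\to\H\otimes\H .
\]
Then $(1\otimes\<\Omega|)V=\Gamma(\beta)$. The normal map $V^*(\,\cdot\otimes1)V$ takes a Wick
monomial in the $\psi(f_i)$ to the same monomial with $\hat f_i(-p)$ multiplied by
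$\overline{\beta(p)}$ for $p>0$. The function
\[
\exp\frac{-itp}{(p+i\alpha)(p+i\epsilon)}
\]
equals $\overline{\beta(p)}$ at $p>0$ and $\beta(p)$ at $-p$. It is bounded and
holomorphic in the upper half-plane. By the Paley--Wiener theorem, this multiplier
preserves the real $L^2$ functions supported in $\RR_+$. So $V^*(\M\otimes1)V\subset\M$,
and Lemma \ref{semigroup} applies.
\end{proof}

It remains to remove $\alpha$ and $\epsilon$. Consider functions on $\RR_+$ such that
\begin{equation}\label{sector}
|\phi|\le\omega^{-2},\qquad\im\phi\ge0,\qquad \re(e^{-i\theta}\phi)+C_0\ge|\phi|/\sqrt2 ,
\end{equation}
where $0<\theta<\pi$ and $C_0\ge0$ are constants. On $\H_\Lambda^G$ take the form
$\<\ba\eta,\phi\,\ba\xi\>$ with domain $\{\xi:|\phi|^{1/2}\ba\xi\in L^2\}$. It is densely
defined by Lemma \ref{singlet}, and after multiplication by $e^{-i\theta}$ it is
closed and sectorial. It thus defines an operator $H(\phi)$ \cite[Chapter VI]{Ka}.
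The numerical range lies in the closed upper half-plane and the resolvent set
meets the lower one, so $iH(\phi)$ generates a contraction semigroup.

\begin{lemma}\label{forms}
Let $\phi_n$ and $\phi$ satisfy (\ref{sector}) with the same constants. Assume that
$|\phi_n|\le|\phi|$ and $\phi_n\to\phi$ pointwise. Then $e^{itH(\phi_n)}\to e^{itH(\phi)}$
strongly on $\H^G_\Lambda$ for $t\ge0$.
\end{lemma}
\begin{proof}
Take $z>0$ so large that $S=z-C_0\ba^*\ba\ge1$ on $\H^G_\Lambda$. Given $\eta$, put
$\xi_n=(z+e^{-i\theta}H(\phi_n))^{-1}\eta$. With $\rho_n=\re(e^{-i\theta}\phi_n)+C_0$ we have
\begin{equation}\label{energy}
\re\<\xi_n,\eta\>=\<\xi_n,S\xi_n\>+\|\rho_n^{1/2}\ba\xi_n\|^2 .
\end{equation}
So $\xi_n$, $\rho_n^{1/2}\ba\xi_n$ and $|\phi_n|^{1/2}\ba\xi_n$ are bounded. Pass to a
subsequence along which $\xi_n\to\xi$ weakly. Testing against functions supported
away from $\omega=0$ shows that the other two sequences converge weakly to
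$\rho^{1/2}\ba\xi$ and $|\phi|^{1/2}\ba\xi$, where $\rho=\lim\rho_n$.

For $\zeta$ in the form domain of $H(\phi)$, the vectors
$\bar\phi_n|\phi_n|^{-1/2}\ba\zeta$ converge in norm, by dominated convergence. We can
therefore pass to the limit in
\[
z\<\zeta,\xi_n\>+e^{-i\theta}\<\ba\zeta,\phi_n\ba\xi_n\>=\<\zeta,\eta\>.
\]
This gives $\xi=(z+e^{-i\theta}H(\phi))^{-1}\eta$, so (\ref{energy}) holds in the limit
too. Both terms on its right side are weakly lower semicontinuous, hence both
converge. In particular $\xi_n\to\xi$ in norm. The resolvents thus converge strongly,
and the Trotter--Kato theorem gives the claim.
\end{proof}

\begin{theorem}\label{LW}
Let $\N$ be the algebra $\F^G(\RR_+)$ acting on $\H^G$. Then
\[
e^{-itP^-}\N e^{itP^-}\subset\N\qquad\text{for all }t\ge0 .
\]
\end{theorem}
\begin{proof}
By Lemmas \ref{semigroup} and \ref{mass}, $e^{itH(\phi_{\alpha,\epsilon})}e_G$ is causal. We
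have
\[
\re\phi_{\alpha,\epsilon}=\frac{\omega^2-\alpha\epsilon}{(\omega^2+\alpha^2)(\omega^2+\epsilon^2)}\le\epsilon^{-2},
\]
so $\phi_{\alpha,\epsilon}-\epsilon^{-2}$ takes values in the second quadrant. Lemma
\ref{forms}, with $\theta=3\pi/4$ and $C_0=2\epsilon^{-2}$, allows us to let $\alpha\to0$.
The function $\phi_{0,\epsilon}$ takes values in the first quadrant. The same lemma,
with $\theta=\pi/4$ and $C_0=0$, allows us to let $\epsilon\to0$. Since $\Lambda$ is
arbitrary, $K=e^{itP^-}e_G$ is causal.

Now $K^*K=e_G$. Compressing both inequalities (\ref{causal}) by $e_G$, we find
\[
K^*AK\le e_G\tilde Ae_G\le K^*AK .
\]
Averaging over $G$ shows that $e_G\M e_G$, restricted to $\H^G$, is $\N$. The theorem
follows.
\end{proof}

Let $\W=\{x:x^+<0<x^-\}$ and $\N(x)=\Ad U(x)(\N)$. We write $\N(x)^t$ for the twisted
commutant, which is the ordinary commutant in case (A). Every double cone has the
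form $O=(x+\W)\cap(y-\W)$ with $y-x\in\W$. Following \cite{Bo}, we put
\[
\A(O)=\N(x)\cap\N(y)^t .
\]

\begin{corollary}\label{net}
In cases (A) and (B), for all $g>0$ and all allowed $m$, the following hold.
\begin{enumerate}
\item $\A$ is an isotonous, graded-local, Poincar\'e covariant net on
two-dimensional Minkowski space, with positive energy and a unique vacuum. Its
even part is local.
\item If the lightlike segment $\{s\}\times I$ lies in $O$, then $\A(O)$ contains
$\Ad e^{isP^-}(\F^G(I))$.
\item $\Omega$ is cyclic and separating for every $\A(O)$.
\item The net has the Bisognano--Wichmann property and satisfies twisted Haag
duality.
\end{enumerate}
\end{corollary}
\begin{proof}
Theorem \ref{LW} and covariance on the ray give $\N(y)\subset\N(x)$ whenever
$y-x\in\overline\W$. Dilations preserve $\N$. Isotony and covariance follow. Two
spacelike separated double cones lie in $x+\W$ and $x-\W$ for some $x$, so their
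algebras lie in $\N(x)$ and $\N(x)^t$. This proves the first statement.

Let $I=(u,u')$. The algebra in the second statement lies in $\N((s,u))\subset\N(x)$.
By graded locality of $\F$ it also lies in $\N((s,u'))^t\subset\N(y)^t$. Its vacuum is
cyclic in $\H^G$ by (F1). Together with locality this gives the third statement.

Letting $s\to0$ in the second statement, we see that the double cones in $\pm\W$
generate $\F^G(\RR_\pm)$. By (F1) these algebras are $\N$ and $\N^t$, and their modular
groups are the dilations, that is, the boosts. Twisted Haag duality is now the
definition of $\A(O)$.
\end{proof}

\section{Existence of particles}
In this section we are in case (B) with $m>0$. The argument is a variant of the
geometric proof of the HVZ theorem; compare \cite{DG} for localization in Fock
space. The confining force is handled by a monotone approximation with forces of
short range.

Write the quark momenta as $p_i=py_i$ with $\sum y_i=1$. This identifies $\Omega^\perp$
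with $L^2(\RR_+)\otimes\K$, where $\K$ is the space of wave functions of the fractions
$y_i$. Translations and dilations act irreducibly on the first factor and
trivially on the second. So $M=1\otimes\sM$ for an operator $\sM$ on $\K^G$. Let $m_0$ be
the bottom of its spectrum.

Choose a smooth nondecreasing function $\vartheta$ which is $0$ on $(-\infty,1]$ and $1$
on $[2,\infty)$. Put $w_\sigma(\omega)=\omega^{-2}\vartheta(\omega/\sigma)$ and, on the whole Fock
space,
\[
P^-_\sigma=\frac{m^2}2d\Gamma(p^{-1})+\frac{g^2}{2\pi}\bj^*w_\sigma\bj,\qquad
H_\sigma=P+P_\sigma^- .
\]
By scaling, $P^-_\sigma$ acts at total momentum $p$ as $\sM^2_{\sigma/p}/2p$, where the
$\sM_\sigma\ge m$ are operators on $\K$. As $\sigma\downarrow0$, the forms $\sM_\sigma^2$ increase
to the form of $\sM^2$. The latter is infinite outside $\K^G$ by Lemma \ref{singlet}.

Let $\mu_\sigma$ be the bottom of the spectrum of $\sM_\sigma$, and let
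$\mu=\lim_{\sigma\to0}\mu_\sigma$. Then $m\le\mu\le m_0$. Let $E_\sigma$ be the bottom of the
spectrum of $H_\sigma$ on $\Omega^\perp$. Distinguishing $p\le\sqrt\sigma$ and $p\ge\sqrt\sigma$
gives $E_\sigma\ge\min\bigl(m^2/2\sqrt\sigma,\ \sqrt2\,\mu_{\sqrt\sigma}\bigr)$. Hence
\begin{equation}\label{Esigma}
\liminf_{\sigma\to0}E_\sigma\ge\sqrt2\,\mu .
\end{equation}

\begin{lemma}\label{cluster}
Fix $\sigma>0$ and $u\in C_c(0,\infty)$ with $\|u\|_2=1$. If unit vectors $\xi_n\in\K$ tend
weakly to zero, then $\Psi_n=u\otimes\xi_n$ satisfies
$\liminf\<\Psi_n,H_\sigma\Psi_n\>\ge2E_\sigma$.
\end{lemma}
\begin{proof}
We may assume that the energies are bounded. By the mass term, the part of $\xi_n$
in which some $y_i<\eta$ has norm $O(\sqrt\eta)$. Deleting this part lowers the free
terms of $H_\sigma$. It changes the Coulomb term, which is bounded on $\H_\Lambda$, by
$O(\sqrt\eta)$. As $\eta$ is arbitrary, we may assume that all $y_i\ge\eta$. Then
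$N\le1/\eta$, and all momenta lie in a compact subset of $(0,\infty)$. Choose
$\zeta\in C_c^\infty(0,\infty)$ with $0\le\zeta\le1$ which equals $1$ on this subset. The
one-particle part of $\K$ is finite-dimensional, so we may also assume $N\ge2$.

We first pass to a space in which the quarks have positions. Let
$\tilde\H\supset\H$ be the Fock space over $L^2(\RR)\otimes R_\CC$. Consider the isometry
$V=\Gamma(\zeta\oplus(1-\zeta^2)^{1/2}):\tilde\H\to\H\otimes\tilde\H$. On finite particle vectors put
\[
\tilde H=V^*(H_\sigma\otimes1)V+E_\sigma\,d\Gamma(1-\zeta^2).
\]
This operator has the same expectation in $\Psi_n$ as $H_\sigma$. Its first term is at
least $E_\sigma(1-\Gamma(1-\zeta^2))$, and $\Gamma(1-\zeta^2)\le d\Gamma(1-\zeta^2)$ for $N\ge1$. So
$\tilde H\ge E_\sigma$ on the orthogonal complement of the vacuum.

We have
\[
j^a(\omega)=\int_0^\infty b(p)^*t^ab(p+\omega)dp+\frac12\int_0^\omega b(p)t^ab(\omega-p)dp .
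\]
Hence $H_\sigma$ is a finite sum of translation invariant Wick monomials of degree two
or four. Each contains at least one creation and one annihilation operator, and
their kernels are smooth at positive momenta. Compression by $V$ multiplies every
leg by $\zeta$. In position space, $\tilde H-E_\sigma N$ is therefore a sum of such
monomials whose kernels are bounded and decay rapidly in the diameter $d$ of the
set of their arguments. By Schur's test, the absolute values of these kernels,
multiplied by $1+d$, define bounded operators for bounded particle number.

For a configuration $X$ of positions let $D(X)$ be its diameter. At fixed $N$ and
$p$, the wave function of $\Psi_n$ in the relative positions is the rescaled Fourier
transform of $\xi_n$. The fractions range over a bounded set, so these transforms
are uniformly bounded and tend to zero pointwise. Consequently
\begin{equation}\label{spread}
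\|\min(1,D^{-1})\Psi_n\|\to0 .
\end{equation}

Put $\chi_z(X)=D(X)^{-1/2}$ if $\min X<z<\max X$, and $\chi_z(X)=0$ otherwise. Then
$\int\chi_z^2dz=1$. Obtain $\tilde H_z$ from $\tilde H$ by deleting the parts of the
kernels with arguments on both sides of $z$. It is the sum of the compressions of
$\tilde H$ to the Fock spaces of the two half-lines. In $\chi_z\Psi_n$ both half-lines
are occupied, so
\begin{equation}\label{cut}
\int\<\chi_z\Psi_n,\tilde H_z\chi_z\Psi_n\>dz\ge2E_\sigma .
\end{equation}

Consider a term of diameter $d$ which takes $X$ to $X'$. It has both incoming and
outgoing points, so it moves each endpoint of the configuration by at most $d$. In
(\ref{cut}) it is multiplied by the integral of $\chi_z(X)\chi_z(X')$ over the
complement of an interval of length $d$. This factor lies in $[0,1]$ and is at
least $1-4d/D(X)$. Its distance from $1$ is thus at most $(1+4d)\min(1,D(X)^{-1})$.
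The term $E_\sigma N$ is unchanged. By the Schur bound and (\ref{spread}), the left side
of (\ref{cut}) differs from $\<\Psi_n,\tilde H\Psi_n\>$ by $o(1)$.
\end{proof}

\begin{theorem}\label{particle}
For $m>0$ and every $g>0$, the spectrum of $\sM$ in $[m_0,2m_0)$ consists of
isolated eigenvalues of finite multiplicity. In particular, the mass shell of mass
$m_0$ is isolated in the energy-momentum spectrum.
\end{theorem}
\begin{proof}
Let $\sigma_n\to0$, and let $\xi_n\in\K$ be unit vectors tending weakly to zero. We claim
that
\begin{equation}\label{threshold}
\liminf\<\xi_n,\sM^2_{\sigma_n}\xi_n\>\ge4\mu^2 .
\end{equation}
Call the left side $\lambda^2$ and assume that it is finite. Fix $\sigma$ and $u$ as in
Lemma \ref{cluster}. For large $n$ we have $\sigma_n\le\sigma/p$ on $\supp u$. So the
lemma and monotonicity give
\[
\int|u(p)|^2\Bigl(p+\frac{\lambda^2}{2p}\Bigr)dp\ge2E_\sigma .
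\]
Concentrate $u$ at $p=\lambda/\sqrt2$ and use (\ref{Esigma}). This gives $\lambda\ge2\mu$,
as claimed. Since $\sM^2\ge\sM^2_{\sigma_n}$, the essential spectrum of $\sM$ lies in
$[2\mu,\infty)$.

It remains to show that $\mu=m_0$. Choose unit vectors $\xi_n$ in the spectral
subspace of $\sM_{\sigma_n}$ for $[\mu_{\sigma_n},\mu_{\sigma_n}+1/n]$. By (\ref{threshold}) they
have a nonzero weak limit point $\xi$. By the monotone convergence theorem for forms
\cite{Si}, $\sM_{\sigma_n}^{-2}$ converges strongly to $\sM^{-2}\oplus0$ on
$\K^G\oplus(\K^G)^\perp$. Hence $(\sM^{-2}\oplus0)\xi=\mu^{-2}\xi$. So $\mu$ is an eigenvalue of
$\sM$, and $\mu=m_0$.
\end{proof}

\section{Concluding remarks: comparison with free fields}
\subsection{Absence of free scalar fields}
For the group $U(1)$ and one massless Dirac fermion, (\ref{formal}) is the Schwinger
model, a free scalar field of mass $g/\sqrt\pi$. This is the value of $m_*$ for
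$k=2$ and $h^\vee=0$. For a simple gauge group the situation is different.

\begin{theorem}
The even part of $\A$ has no Poincar\'e covariant subnet which is isomorphic,
together with its vacuum, to the net of a free scalar field of positive mass.
\end{theorem}
\begin{proof}
The even part $\B$ of $\F$ is a loop group net. In case (B) it is that of
$\mathrm{Spin}(\dim R)$ at level one. Such nets are split and strongly additive
\cite{GF,TL}. By Xu's theorem \cite{Xu}, their fixed point nets under compact groups
are strongly additive. Hence $\B^G((u,u'))=\B^G((u,\infty))\cap\B^G((u',\infty))'$.

Suppose that a free field $\Phi$ generates such a subnet. Let $f$ be real with
support in $(u,u')$, and smear $\partial_-\Phi$ with $f$ on the ray. The resulting Weyl
operators lie in the algebras of both wedges $(0,u)+\W$ and $(0,u')-\W$, hence in
$\B^G((u,u'))$. So $\partial_-\Phi(f)\Omega$ lies in the standard real subspace of this
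interval.

We use the following result of \cite{GLW}. The irreducible M\"obius representations
of lowest weight $n\ge1$ all restrict to the same irreducible representation of
translations and dilations. In this identification their real subspaces agree for
half-lines, while for a bounded interval the subspace of weight $n$ has
codimension $n-1$ in that of weight one. Now $\partial_-\Phi(f)\Omega=h_f\otimes\xi$, where the
$h_f$ are dense in the subspace of weight one, and $\xi$ is a mass eigenvector in the
multiplicity space. It follows that $\xi$ has lowest weight one.

In case (A) there is no singlet of weight one. In case (B) such a singlet is
created by a current ${:}\psi S\psi{:}$, where $S$ commutes with $G$. Its wave function
is constant in the fractions, so for $m>0$ the mass term diverges on it. For $m=0$
we note that $\operatorname{tr}(St^a)=0$, because the Lie algebra is perfect. The current
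then commutes with the $J^a$, and $\xi$ has mass zero. Each case is a contradiction.
\end{proof}

\subsection{Remaining problems}
Corollary \ref{net} and Theorem \ref{particle} provide the hypotheses of
Haag--Ruelle scattering theory for $m>0$. Nontriviality of the scattering matrix
and asymptotic completeness remain open, as does the existence of an isolated mass
shell for $m=0$.

We have constructed one vacuum of each model, the one with no electric flux at
infinity. If $m=0$ and (\ref{conformal}) fails, a single light ray sees only the
massless particles which cross it. The second copy of the coset theory, which is
expected to decouple \cite{KS}, is not part of our Hilbert space.

\end{document}
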